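\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\prob}{\mathbf{P}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\Cost}{\mathsf{Cost}}
\newcommand{\Err}{\mathsf{Err}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\trho}{\tilde{\rho}}

\title{A First-Order Phase Transition for Hard Particles in the Continuum:\\ $L_\infty$ Geometry and Entropic Patching}
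\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the classical gas of identical hard particles in $\R^d$ and prove that it can have a first-order phase transition. For every $d\ge2$ we construct a rigid molecule, a finite union of congruent balls, such that the density of the gas of its non-overlapping translates is a discontinuous function of the activity. The same holds for a convex particle in a periodic slab $\R^d\times\T^m$, and for a continuous, nonnegative pair potential with compact support in $\R^d$. The finite-range examples known to us need several species, many-body forces, or a potential that is not translation invariant.

The particles are built from the $L_\infty$ ball in a high-dimensional torus. Following Bangachev and Bresler, we treat this ball as an \textsf{AND} of one-dimensional constraints and expand over their complements. Collisions then behave like independent edges, so hard exclusion imitates a weak repulsion whose mean-field limit has a uniform phase and a layered phase. An entropy argument, which needs no decay of correlations in either phase, shows that the transition is present before the limit is taken.
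\end{abstract}

\tableofcontents

\section{Introduction}

Fluids and solids are commonly modeled as systems of identical particles that move in Euclidean space and interact in pairs. In the simplest such models the only interaction is that two particles may not overlap. Simulations indicate that this is already enough to make the density jump as the gas is compressed. The formal setting is the following.

\begin{definition}[Repulsive Gas]\label{def:gas}
Let $\varphi:\R^d\to[0,\infty]$ be even, measurable and of bounded support. The gas with activity $z>0$ on the torus $\Lambda=(\R/L\Z)^d$ is the point process with partition function
\[
Z_L(z)=\sum_{k\ge0}\frac{z^k}{k!}\int_{\Lambda^k}\exp\Big(-\sum_{i<j}\varphi(x^i-x^j)\Big)\,dx^1\cdots dx^k .
\]
Its \emph{pressure} is $\mathsf p(z)=\lim_{L\to\infty}L^{-d}\log Z_L(z)$. The gas has a \emph{first-order phase transition} if $\mathsf p$ is not differentiable at some $z>0$. For a bounded open set $P$, the \emph{hard-particle gas of $P$} is given by $\varphi=\infty$ on $P-P$ and $\varphi=0$ elsewhere.
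\end{definition}

In the hard-particle gas, the translates $x^i+P$ are required to be disjoint. The pressure exists and is convex in $\log z$ \cite{Rue69}. Its derivative in $\log z$ is the density, so a first-order transition is a jump of the density. At small $z$ the pressure is analytic \cite{Rue69,MP23}. Proving a singularity for a finite-range pair interaction in the continuum is a long-standing problem (see the discussions in \cite{LMP99,MP23}). We consider its purely repulsive form.

\begin{problem}\label{prob:main}
Does some repulsive gas in $\R^d$ have a first-order phase transition? Does some hard-particle gas?
\end{problem}

The known transitions use features that Definition~\ref{def:gas} does not allow. Ruelle \cite{Rue71} and Georgii and H\"aggstr\"om \cite{GH96} use several species related by a symmetry. Johansson \cite{Joh95} uses an attraction of infinite range. Lebowitz,  Mazel and Presutti \cite{LMP99} prove a liquid--vapor transition for one species at finite range, with a pair attraction and a four-body repulsion. He, Jauslin, Lebowitz and Peled \cite{HJLP25} treat a finite-range pair potential, which depends on a partition of space into cubes. For hard particles, the closest result is due to Bowen, Lyons, Radin and Winkler \cite{BLRW06}: certain planar molecules interlock into an infinite cluster at high density. As far as we know, their argument does not give a singularity of the pressure. Finally, transitions are known in the limit of infinitely weak and long-ranged forces \cite{LP66,GP69}, where repulsion alone can destabilize the uniform state \cite{GK77}.

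\medskip

In this paper we answer both questions of Problem~\ref{prob:main} affirmatively. We know of no earlier proof of either statement, although we may be unaware of very recent preprints.

\subsection{Main Results for Hard Particles}

\begin{theorem}[Rigid Molecules in Euclidean Space]\label{thm:molecule}
For every $d\ge2$ there is a finite union $P\subset\R^d$ of congruent open balls whose hard-particle gas has a first-order phase transition.
\end{theorem}

The balls that form one molecule may overlap, and our molecule is not connected. It is obtained from a convex particle in a larger space. Let $\T=\R/2\Z$, with Haar probability measure. Definition~\ref{def:gas} applies to $\R^d\times\T^m$ after replacing $\Lambda$ by $\Lambda\times\T^m$.

\begin{theorem}[Convex Particles in a Periodic Slab]\label{thm:convex}
For every $d\ge2$ and all large $m$ there is a centrally symmetric open convex set $\mathbf P\subset(-\frac12,\frac12)^{d+m}$ whose hard-particle gas in $\R^d\times\T^m$ has a first-order phase transition.
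\end{theorem}

The first ingredient of the proof comes from random graph theory. Bangachev and Bresler \cite{BB24}, building on \cite{FGKS23}, study the graph in which random points of $\T^m$ are adjacent when they are close in $L_\infty$. Their key idea is that adjacency is an \textsf{AND} over the coordinates. Subgraph probabilities therefore factorize, and each factor can be expanded in the rare events that two coordinates are almost antipodal. For large $m$ the graph is then a small perturbation of the Erd\H{o}s--R\'enyi graph. What matters for us is that the $L_\infty$ ball is also \emph{convex}, and hence has the form $P-P$. So the collisions of actual particles can behave like independent edges of small probability. By varying the radius of the ball, we make that probability a prescribed function of the displacement in $\R^d$. The estimates of \cite{BB24} average over all points, whereas we need a one-sided estimate for arbitrary points (Lemma~\ref{lem:linfty}).

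The second ingredient handles the resulting weak repulsion. Its denser mean-field phase consists of layers, which can be shifted continuously. The standard Pirogov--Sinai theory \cite{FV17,LMP99} needs finitely many ground states, and so does not apply. We instead take independent samples of a hypothetical mixture of the phases, and patch them together into configurations that contain only one phase each. An entropy inequality shows that this lowers the free energy, contradicting the variational principle.

\subsection{Additional Results}

The patching argument also covers the weak repulsion itself.

\begin{theorem}[Soft Repulsion]\label{thm:soft}
For every $d\ge2$ there is an even, continuous, log-concave function $K:\R^d\to[0,\infty)$ with compact support such that, for all large $N$, the gas with $\varphi=K/N$ has a first-order phase transition.
\end{theorem}

\section{Preliminaries and Notation}

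\paragraph{Conventions.} The letter $C$ denotes constants that depend only on $d$. A \emph{cube} is a set $v+[0,1)^d$ with $v\in\Z^d$, and we denote it by $v$. The distance between cubes, and later between boxes, is the $L_\infty$ distance between their indices. \emph{Adjacent} means at distance $1$, and \emph{connected} refers to this adjacency. We write $v^+$ for the set of cubes within distance $1$ of $v$.

\paragraph{Information Theory.} We write $H$ for Shannon entropy. The Gibbs variational principle states that $-\log\E_\pi e^{-U}=\min_\mu\{\KL(\mu\|\pi)+\E_\mu U\}$. Comparison with a geometric law shows that a nonnegative integer random variable $Y$ satisfies
\begin{equation}\label{eq:code}
H(Y)\le\delta\,\E Y+\log(2/\delta)\qquad(0<\delta\le1).
\end{equation}
We use Shearer's inequality \cite{CGFS86} in the following form. If a random index set $U$ is independent of the random vector $Y$ and contains each index with probability $t$, then $H(Y_U\mid U)\ge tH(Y)$.

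\paragraph{Repulsive Gases.} The number $Y$ of particles in a cube satisfies $\E Y\le z$ and $\E Y(Y-1)\le z^2$ \cite{Rue69}. If $\mathsf p$ is differentiable at $z$, then by Chernoff's bound the number of particles divided by $L^d$ converges in mean to $z\mathsf p'(z)$.

\paragraph{Lattice Geometry.} Let $d\ge2$. We use three standard facts.
\begin{enumerate}
\item[(L1)] At most $C^s$ connected sets of $s$ sites contain a given site \cite{FV17}.
\item[(L2)] If $S\subseteq\{1,\dots,k\}^d$ is joined to its complement in this grid by $e$ nearest-neighbor edges, then $\min(|S|,k^d-|S|)\le Ce^{d/(d-1)}$ \cite{BL91}.
\item[(L3)] Let $\Gamma\subset\Z^d$ be finite and connected. Its \emph{hull} is the set of sites from which no nearest-neighbor path avoiding $\Gamma$ leads to infinity. The sites outside the hull that are adjacent to $\Gamma$ form a connected set \cite{Tim13}.
\end{enumerate}

\section{Hard Particles from \texorpdfstring{$L_\infty$}{Sup-Norm} Geometry}\label{sec:construction}

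\subsection{The Approach}

\paragraph{Step 1: A Kernel with Two Phases.} We find $K\ge0$ whose mean-field free energy is the integral of a nonnegative local density. The density vanishes only on the uniform profile and on the translates of one layered profile (Section~\ref{sec:kernel}).

\paragraph{Step 2: Imitating the Kernel.} We construct particles that, at displacement $x$, collide with probability $K(x)/N$ and almost independently (Sections~\ref{sec:and} and~\ref{sec:particles}).

\paragraph{Step 3: Localizing the Error.} The true free energy differs from the mean-field one by a small amount per unit volume. This error cannot be discarded, since interfaces between the phases may be far too sparse to outweigh it. We split it among the cubes so that, when configurations are cut and pasted, each cube keeps its share (Section~\ref{sec:patching}).

\paragraph{Step 4: Removing the Interfaces.} If the density were continuous, then at some activity the gas would be a mixture of the phases. Unmixing it removes interfaces and creates seams inside each phase. A seam is much cheaper than an interface, because layers can be realigned slowly (Section~\ref{sec:main}).

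\subsection{The Mean-Field Kernel}\label{sec:kernel}

Let $h(s)=s\log s-s+1\ge0$. For $\nu\ge0$ on $(\R/\Z)^d$, put $\hat\nu_j=\int\nu(x)e^{-2\pi ijx_1}dx$ and
\[
\Psi(\nu)=\int h(\nu)+\frac\lambda2(\hat\nu_0-1)^2-\beta_1|\hat\nu_1|^2-\beta_2|\hat\nu_2|^2 .
\]
Two resonant Fourier modes are a known source of discontinuous mean-field transitions \cite{CP10,CGPS20}. We need the following precise statement, proved in Appendix~\ref{app:omitted}.

\begin{proposition}\label{prop:kernel}
There are $\lambda>10^4$ and $\beta_1,\beta_2\in(0,1)$ such that $\Psi\ge0$ and the zeros of $\Psi$ are exactly the constant $1$ and the translates $\nu_*(x_1-s)$ of one positive real-analytic function with mean $r>1$.
\end{proposition}

We fix these absolute constants. The zeros of $\Psi$, extended periodically, are the \emph{ground states}. The constant has \emph{type $0$} and the others have \emph{type $1$}. Define
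\[
K(x)=\big(\lambda-2\beta_1\cos2\pi x_1-2\beta_2\cos4\pi x_1\big)\prod_{i=1}^d(1-|x_i|)_+ .
\]
The function $K^{1/m}$ is concave on $(-1,1)^d$ for $m\ge d+1$. To see this, let $K_1(t)$ be the product of the two factors that depend on $t=x_1$. The logarithm of the trigonometric factor has first and second derivatives bounded by $0.1$. So on $(0,1)$, with $s=1/(1-t)$, the function $u=\log K_1$ satisfies $u''+\frac12(u')^2\le-s^2+0.1+\frac12(s+0.1)^2<0$. As $K_1$ is even and has a concave corner at $0$, the function $\sqrt{K_1}$ is concave. Thus $K^{1/(d+1)}$ is a geometric mean of $d+1$ concave functions, which gives the claim.

For $\rho\ge0$ on $\Lambda$, the \emph{excess} $w_x(\rho)$ is the value of $\Psi$ at the restriction of $\rho$ to the \emph{window} $x+[-\frac12,\frac12)^d$, read modulo $\Z^d$. Integrating over $x$ gives
\begin{equation}\label{eq:local}
\int_\Lambda w_x(\rho)\,dx=\int_\Lambda\Big(h(\rho)-\lambda\rho+\frac\lambda2\Big)+\frac12\langle\rho,K*\rho\rangle .
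\end{equation}
Writing the energy as an integral over windows is a device from \cite{LMP99}.

We compare profiles on a set $S$ by $\Delta_S(\rho,\rho')=\int_S\big(|\rho-\rho'|+|h(\rho)-h(\rho')|\big)$. A ground state $\nu_0$ is a strictly positive minimizer of $\Psi$. Hence, whenever the respective distance is small enough,
\begin{equation}\label{eq:near}
\Psi(\nu)\le C\Delta(\nu,\nu_0)\qquad\text{and}\qquad\Psi(\nu)\le C\|\nu-\nu_0\|_\infty^2 .
\end{equation}
The following converse is also proved in Appendix~\ref{app:omitted}.

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $S$ be a rectangular block of cubes and $\epsilon>0$. There is $\kappa>0$, depending only on $\epsilon$ and the side lengths of $S$, with the following property. If the integral of $w_x(\rho)$ over the $1$-neighborhood of $S$ is at most $\kappa$, then $\Delta_S(\rho,\nu_0)\le\epsilon$ for some ground state $\nu_0$.
\end{lemma}

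\subsection{Expanding the \textsf{AND} over Coordinates}\label{sec:and}

Let $\|\cdot\|_\infty\in[0,1]$ be the $L_\infty$ distance to $0$ in $\T^m$. A ball of radius $\tau$ has measure $\tau^m$.

\begin{lemma}\label{lem:linfty}
Let $y^1,\dots,y^k\in\T^m$ and $\tau_1,\dots,\tau_k\in[0,1]$ be arbitrary, and let $y$ be uniform in $\T^m$. Then
\[
\prob\big[\|y-y^i\|_\infty\ge\tau_i\text{ for all }i\big]\ \ge\ \prod_{i=1}^k(1-\tau_i^m)-\frac{2^{k+1}k^2}{m}.
\]
\end{lemma}

\begin{proof}
Let $E_i$ be the event $\|y-y^i\|_\infty<\tau_i$. It occurs exactly when, for every coordinate $u$, the point $y_u$ avoids the arc $I_{i,u}$ of measure $1-\tau_i$ centered at the antipode of $y^i_u$. So for nonempty $A\subseteq[k]$,
\[
\prob\Big[\bigcap_{i\in A}E_i\Big]=\prod_{u=1}^m(1-a_u),\qquad a_u=\Big|\bigcup_{i\in A}I_{i,u}\Big| .
\]
Now replace each $y_u$ by an independent Poisson process on $\T$ with Haar intensity. Let $E_i'$ be the event that all the arcs $I_{i,u}$ are empty. Then $\prob[\bigcap_{i\in A}E_i']=e^{-\sum a_u}$. Put $a=\max_{i\in A}(1-\tau_i)$, so that $a\le a_u\le ka$. Since $1-t^2\le(1-t)e^t\le1$ on $[0,1]$,
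\[
0\le e^{-\sum a_u}-\prod_u(1-a_u)\le e^{-\sum a_u}\sum_ua_u^2\le e^{-ma}mk^2a^2\le\frac{k^2}m .
\]
By inclusion--exclusion, the probability that no $E_i$ occurs is within $2^kk^2/m$ of the probability that no $E_i'$ occurs. The complements of the $E_i'$ are increasing events of a Poisson process. By Harris' inequality \cite{LP17}, they all occur with probability at least $\prod_i(1-\prob[E_i'])$. The last display, applied to a single ball, gives $\prob[E_i']\le\tau_i^m+1/m$, and the lemma follows.
\end{proof}

\subsection{The Particles}\label{sec:particles}

Let $N>2\max K$, and split each cube into \emph{cells} of side $\sigma$. In $\R^d\times\T^m$, cubes and cells are multiplied by $\T^m$. Write $\bar p$ for the component of a point $p$ in $\R^d$. For a cell $c$ and particles at $p^1,\dots,p^k$, let $f$ be the fraction of positions in $c$ at which a new particle overlaps none of them. Let $f_0$ be the average of $\prod_i(1-K(\bar p-\bar p^{\,i})/N)$ over $p\in c$. This is the value that independent collisions would give.

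\begin{definition}[Pseudorandom Particle]\label{def:pseudo}
A particle is \emph{$(\sigma,N,J,\xi)$-pseudorandom} if for every cell $c$ and every $k\le J$:
\begin{enumerate}
\item[(a)] $f\ge f_0-\xi$ for all positions $p^1,\dots,p^k$;
\item[(b)] $\E f\le\E f_0+\xi$ when the $p^i$ are independent and uniform in any prescribed cells.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:particles}
Fix $\sigma,N,J$ and $\xi>0$. For all large $m$ there is a centrally symmetric open convex $(\sigma,N,J,\xi)$-pseudorandom particle $\mathbf P\subset(-\frac12,\frac12)^{d+m}$ in $\R^d\times\T^m$. There is also a $(\sigma,N,J,\xi)$-pseudorandom particle $P\subset(-\frac12,\frac12)^d$ in $\R^d$ that is a finite union of congruent open balls.
\end{proposition}

\begin{proof}
Put $\tau(x)=(K(x)/N)^{1/m}$ and
\[
\mathbf B=\{(x,y)\in(-1,1)^{d+m}:\|y\|_\infty<\tau(x)\},\qquad\mathbf P=\tfrac12\mathbf B .
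\]
The set $\mathbf B$ is open, symmetric and convex, so $\mathbf P-\mathbf P=\mathbf B$. We regard both sets as subsets of $\R^d\times\T^m$. For large $m$, Lemma~\ref{lem:linfty} gives (a) with error $\xi/2$. In (b) we have $\E f=\E f_0$.

For the second statement we wind $\R^d$ around the torus. Fix such an $m$, and fix $\alpha\in\R^m$ with rationally independent entries. For a large frequency $\omega$, consider the homomorphism $\iota(x)=(x,\omega x_1\alpha)\in\R^d\times\T^m$, and put $P_0=\iota^{-1}(\mathbf P)$. Let $\epsilon=\xi/(2Jm)$, and let $\mathbf B_\epsilon\subset\mathbf B$ be the compact convex set $\{\|y\|_\infty\le\tau(x)-\epsilon\}$. For large $\omega$,
\begin{equation}\label{eq:sandwich}
\iota^{-1}(\mathbf B_\epsilon)\subseteq P_0-P_0\subseteq\iota^{-1}(\mathbf B).
\end{equation}
The second inclusion is clear. For the first, note that $\mathbf P$ contains the $\epsilon'$-neighborhood of $\frac12\mathbf B_\epsilon$ for some $\epsilon'>0$. By Kronecker's theorem, the image of $\iota$ is $\epsilon'$-dense for large $\omega$. If $\iota(x)=q\in\mathbf B_\epsilon$, choose $x'$ with $\iota(x')$ within $\epsilon'$ of $q/2$. Then both $x'$ and $x'-x$ lie in $P_0$.

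The left side of \eqref{eq:sandwich} is compact. So \eqref{eq:sandwich} still holds for some open set whose closure is a compact subset of $P_0$. Cover this closure by finitely many congruent open balls inside $P_0$. Their union $P$ satisfies \eqref{eq:sandwich} as well.

Let $x$ be uniform in $[0,\sigma)^d$. By the Riemann--Lebesgue lemma, the law of $\iota(x)$ converges weakly to the uniform law on $[0,\sigma)^d\times\T^m$ as $\omega\to\infty$. The convergence is uniform over unions of at most $J$ translates of $\mathbf B$ or of $\mathbf B_\epsilon$, since thin neighborhoods of their boundaries have uniformly small measure. By translation it is uniform over all cells. For large $\omega$, the second inclusion in \eqref{eq:sandwich} now transfers (a) from $\mathbf P$ to $P$. The first inclusion shows that a random $p^i$ excludes a given point $x$ with probability at least
\[
\E\,(\tau(x-p^i)-\epsilon)_+^m-o(1)\ \ge\ \E\,K(x-p^i)/N-m\epsilon-o(1).
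\]
Since the $p^i$ are independent, (b) follows.
\end{proof}

\section{Patching Configurations}\label{sec:patching}

Put $C_0=e^{\lambda+2}$, and fix a constant $M\ge2\max\nu_*$ with $M(\log M-\lambda-3)\ge7^dC_0$. Let $\delta\in(0,1)$. We choose $\sigma$ small, then $N$ large, then $\xi$ small, each in terms of $\delta$ and the earlier choices. We use either particle from Proposition~\ref{prop:particles}, with $J=3^dMN$. Only particles in equal or adjacent cubes can overlap. The activity is
\[
z=Ne^{\lambda+a},\qquad|a|\le\delta .
\]

\subsection{Counts and Their Cost}

A \emph{count vector} $n=(n_c)$ records the number of particles in each cell. Let $\pi_n$ be the law of independent labeled points, $n_c$ of which are uniform in $c$. Let $\Theta(n)=-\log\pi_n(\text{no overlap})$, and call $n$ \emph{feasible} if $\Theta(n)<\infty$. Define
\[
G_v(n)=\sum_{c\subset v}\log\frac{n_c!}{(z\sigma^d)^{n_c}},\qquad
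\Cost(n)=\frac1N\Big(\sum_vG_v(n)+\Theta(n)\Big)+\Big(1+\frac\lambda2\Big)L^d .
\]
Since $Z_L=\sum_n\exp(-\sum_vG_v-\Theta)$, the variational principle gives
\begin{equation}\label{eq:var}
F:=\frac{\log Z_L}N-\Big(1+\frac\lambda2\Big)L^d=\max\Big\{\frac{H(n)}N-\E\,\Cost(n)\Big\}.
\end{equation}
The maximum is over all random count vectors, and the counts of the gas attain it.

The \emph{profile} of $n$ is the function $\rho$ that equals $n_c/(N\sigma^d)$ on $c$. The \emph{mass} of a cube is $y_v=\int_v\rho$. By Stirling's formula,
\begin{equation}\label{eq:stirling}
0\le\frac{G_v}N+1-\int_v\big(h(\rho)-(\lambda+a)\rho\big)\le\frac{1+\log(1+Ny_v)}{N\sigma^d}.
\end{equation}
A cube is \emph{overfull} if $y_v>M$, and \emph{spoiled} if it is within distance $3$ of an overfull cube. The \emph{trimmed profile} $\trho$ is $0$ on spoiled cubes and equals $\rho$ elsewhere.

Let $n$ be feasible, and let $X$ have the law $\pi_n$ conditioned on no overlap. For disjoint sets of cubes $S$ and $U$, write $X_S$, $\rho_S$ and $\pi_{n,S}$ for the restrictions to $S$, and put
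\[
D(S\mid U)=\frac1N\,\E\,\KL\big(\mathrm{law}(X_S\mid X_U)\,\big\|\,\pi_{n,S}\big),\qquad
\En_\rho(S\mid U)=\tfrac12\langle\rho_S,K*\rho_S\rangle+\langle\rho_S,K*\rho_U\rangle .
\]
Both quantities are nonnegative, increase with $U$, and obey the chain rule. Order the cubes lexicographically, and let ${<}v$ be the set of cubes before $v$. Then $\Theta(n)/N=\sum_vD(v\mid{<}v)$.

\begin{lemma}\label{lem:entropy}
Let $v\notin U$.
\begin{enumerate}
\item Suppose that no cube of $v^+$ is overfull. For any positions of the particles in $U$, the $\pi_{n,v}$-probability that the particles in $v$ overlap neither each other nor those in $U$ is at least $\exp(-N\En_\rho(v\mid U)-\delta N)$.
\item If $n$ is feasible and $v$ is not spoiled, then $|D(v\mid U)-\En_\rho(v\mid U)|\le C\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the particles of $v$ one at a time. For a particle $p$, let $f^p$ and $f_0^p$ be the quantities of Definition~\ref{def:pseudo} for its cell, computed from the earlier particles of $v$ and the particles of $U\cap v^+$. There are at most $J$ of these, so $f_0^p\ge1/C$. Since $K$ is Lipschitz, for all positions of the particles we have
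\begin{equation}\label{eq:sumf}
\Big|\sum_p\log\frac1{f_0^p}-N\En_\rho(v\mid U)\Big|\le C(\sigma N+1).
\end{equation}
Part 1 follows from $f^p\ge f_0^p-\xi$.

For the lower bound in part 2 we assume only that no cube within distance $2$ of $v$ is overfull. Given the particles outside $v^+$, the law of $X_{v^+}$ is $\pi_{n,v^+}$ conditioned on an event. By part 1 this event has probability at least $e^{-CN}$. So $X_{v^+}$ has density at most $e^{CN}$ with respect to $\pi_{n,v^+}$. Under $\pi_{n,v^+}$, the variable $f^p-f_0^p+\xi$ is nonnegative and has mean at most $2\xi$. By Markov's inequality, $X$ therefore satisfies $f^p\le f_0^p+\sqrt\xi$ except with probability $2e^{CN}\sqrt\xi$. Given $X_U$ and the earlier particles of $v$, the particle $p$ is confined to a fraction $f^p$ of its cell. Hence
\[
ND(v\mid U)\ge\sum_p\E\log\frac1{f^p}\ge N\En_\rho(v\mid U)-\delta N ,
\]
by \eqref{eq:sumf} and because $\xi$ was chosen after $N$.

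For the upper bound, put $S=v^+\setminus(U\cup\{v\})$, and let $U'\supseteq U$ be the complement of $S\cup\{v\}$. Then
\[
D(v\mid U)\le D(v\mid U')=D(S\cup\{v\}\mid U')-D(S\mid U'\cup\{v\}).
\]
The first term is $1/N$ times the expectation of minus the logarithm of a probability of no overlap. By part 1 it is at most $\En_\rho(S\cup\{v\}\mid U')+C\delta$. By the lower bound and the chain rule, the second term is at least $\En_\rho(S\mid U'\cup\{v\})-C\delta$. The two energies differ by $\En_\rho(v\mid U')=\En_\rho(v\mid U)$.
\end{proof}

\subsection{The Patching Inequality}

For a set $V$ of cubes, let $\partial V$ be the set of cubes of $V$ that are adjacent to its complement.

\begin{proposition}\label{prop:patch}
To each feasible $n$ one can assign numbers $\Err_v(n)\ge\delta y_v-C\delta$ with the following properties.
\begin{enumerate}
\item $\Cost(n)=\int w_x(\trho)\,dx+\sum_v\Err_v(n)$.
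\item Let $n^1,n^2,\dots$ be feasible, and let $Q,V_1,V_2,\dots$ be disjoint sets of cubes. Suppose that distinct $V_i$ are not adjacent, and that no cube of $V_i$ adjacent to $Q$ is spoiled for $n^i$. Let $n'$ equal $n^i$ on $V_i$, have no overfull cube in $Q$, and vanish elsewhere. Let $\rho'$ equal $\trho^{\,i}$ on $V_i$ and the profile of $n'$ elsewhere. Then
\[
\Cost(n')\le\int w_x(\rho')\,dx+\sum_i\sum_{v\in V_i}\Err_v(n^i)+C\delta|Q|+C\sum_i\big(\delta|\partial V_i|+|\partial^*V_i|\big),
\]
where $\partial^*V_i$ is the set of cubes of $\partial V_i$ that are spoiled for $n^i$.
\end{enumerate}
\end{proposition}

The number $\Err_v(n)$ may depend on counts arbitrarily far from $v$. We never need to bound this dependence.

\begin{proof}
First define
\[
\Err^0_v=\frac{G_v}N+1+D(v\mid{<}v)-\int_v\big(h(\trho)-\lambda\trho\big)-\En_{\trho}(v\mid{<}v).
\]
By \eqref{eq:local}, these numbers satisfy part 1. If $v$ is not spoiled, then \eqref{eq:stirling}, Lemma~\ref{lem:entropy} and $\En_{\trho}\le\En_\rho$ give $\Err^0_v\ge-C\delta$. If $v$ is spoiled, then \eqref{eq:stirling} and Jensen's inequality give
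\[
\Err^0_v\ge G_v/N\ge y_v(\log y_v-\lambda-2).
\]
This is always at least $y_v-C_0$, and it is at least $y_v+7^dC_0$ when $v$ is overfull. Let each overfull cube transfer the amount $C_0$ to each cube within distance $3$, and call the resulting numbers $\Err_v$. They satisfy part 1 and the stated lower bound.

For part 2, we construct a random configuration with counts $n'$ and no overlaps. Take independent configurations $X^i$ for the vectors $n^i$, and keep $X^i_{V_i}$. Then fill the cubes of $Q$ one at a time, each from $\pi_{n',v}$ conditioned on creating no overlap. Let $U_v$ be the set of cubes filled before $v\in Q$, including all the $V_i$. The variational principle and part 1 of Lemma~\ref{lem:entropy} give
\begin{equation}\label{eq:trial}
\frac{\Theta(n')}N\le\sum_i\sum_{v\in V_i}D^i(v\mid V_i\cap{<}v)+\sum_{v\in Q}\big(\En_{\rho'}(v\mid U_v)+\delta\big),
\end{equation}
where $D^i$ is computed for $n^i$. For $v\in V_i$ we claim that
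\[
D^i(v\mid V_i\cap{<}v)-\En_{\trho^{\,i}}(v\mid V_i\cap{<}v)\le D^i(v\mid{<}v)-\En_{\trho^{\,i}}(v\mid{<}v)+C\delta\,\mathbf 1[v\in\partial V_i].
\]
If $v\notin\partial V_i$ or $v$ is spoiled, then the two energies are equal and the claim is the monotonicity of $D^i$. Otherwise it follows from part 2 of Lemma~\ref{lem:entropy}, since trimming can only reduce the interaction of $v$ with $({<}v)\setminus V_i$.

Insert the claim into \eqref{eq:trial}. The energies $\En_{\trho^{\,i}}(v\mid V_i\cap{<}v)$ and $\En_{\rho'}(v\mid U_v)$ add up to $\frac12\langle\rho',K*\rho'\rangle$. Using \eqref{eq:stirling} on $Q$ and then \eqref{eq:local}, we obtain part 2 with $\Err^0$ in place of $\Err$. Finally, consider a transfer across the boundary of $V_i$. Some cube of $\partial V_i$ is within distance $3$ of the overfull cube that makes it. So there are at most $C|\partial^*V_i|$ such transfers.
\end{proof}

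The \emph{rounding} of a function $\nu$ is the count vector $n_c=\lfloor N\int_c\nu\rfloor$. If $\nu$ is $C$-Lipschitz, then the profile of its rounding is uniformly within $\delta^2$ of $\nu$, by the choice of $\sigma$ and $N$.

\begin{corollary}\label{cor:global}
We have $F\ge-C\delta L^d$, and the gas satisfies $\E\int w_x(\trho)\,dx\le C\delta L^d$. If $\delta$ is small and $\mathsf p$ is differentiable everywhere, then $z\mathsf p'(z)=N(1+r)/2$ for some $|a|\le\delta$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:patch} with $Q$ the set of all cubes and $n'$ the rounding of a ground state. This gives $\Cost(n')\le C\delta L^d$, so $F\ge-C\delta L^d$. For the gas, \eqref{eq:code} gives $H(n)/N\le\E\sum_v(\delta y_v+\delta)$. Hence $F\le-\E\int w_x(\trho)\,dx+C\delta L^d$, which proves the second claim.

We may choose $\sigma,N,\xi$ so that, at $a=0$, these estimates also hold with $\delta^2$ in place of $\delta$. Changing $a$ from $0$ lowers $\Cost(n')$ by $a\sum_vy_v$. Using both types of ground state, we get
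\[
F(a)-F(0)\ge\big(\max(a,ra)-C\delta^2\big)L^d .
\]
Take $a=\pm\delta$ and let $L\to\infty$. By the mean value theorem, $z\mathsf p'(z)/N$ takes a value at most $1+C\delta$ and a value at least $r-C\delta$. The derivative of a differentiable convex function is continuous, and the last claim follows.
\end{proof}

\section{The Phase Transition}\label{sec:main}

We now prove Theorems~\ref{thm:molecule} and~\ref{thm:convex}. The parameters are chosen in the following order.
\begin{enumerate}
\item Take $\theta>0$ small in terms of $d$, and put $\gamma=\theta^{d/(d-1)}$.
\item Take integers $b$ and $T$ with $e^{-b}\le\gamma$ and $1/T\le\gamma$.
\item Take an integer $\ell$ that is large in terms of $\theta$ and $T$, and put $\delta=\gamma/\ell$.
\item Take $\sigma,N,\xi$ and the particle as in Section~\ref{sec:patching}, with $N\ge b/\gamma$.
\end{enumerate}
Suppose, for a contradiction, that $\mathsf p$ is differentiable everywhere. Fix the activity given by Corollary~\ref{cor:global}, and let $n$ be the counts of the gas. Finally, take $L=\ell L'$ with $L'$ a large integer, and divide $\Lambda$ into \emph{boxes} $\ell(j+[0,1)^d)$, indexed by $j\in(\Z/L'\Z)^d$.

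\subsection{Phases and Walls}

A cube has \emph{type $0$} if $\int_v\trho$ is within $(r-1)/100$ of $1$, and \emph{type $1$} if it is within $(r-1)/100$ of $r$. It is \emph{defective} unless all cubes of $v^+$ have one and the same type. By Lemma~\ref{lem:rigid}, the $2$-neighborhood of a defective cube carries excess at least $1/C$.

A box is \emph{costly} if the integral of $w_x(\trho)$ over it is at least $\theta\ell^{d-1}$. It is \emph{bad} if it is within distance $3$ of a costly box, and \emph{good} otherwise. By Corollary~\ref{cor:global} and Markov's inequality,
\begin{equation}\label{eq:pbad}
\prob[j\text{ is bad}]\le C\delta\ell/\theta=C\theta^{1/(d-1)} .
\end{equation}

Let $j$ be good. The boxes within distance $2$ of $j$ contain at most $C\theta\ell^{d-1}$ defective cubes. Apply (L2) to the set of cubes of type $0$ in these boxes. As $\ell$ is large, there is an $s\in\{0,1\}$ such that
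\begin{equation}\label{eq:pure}
\text{all but }C\gamma\ell^d\text{ of the cubes in the boxes within distance $2$ of $j$ have type }s .
\end{equation}
We then say that $j$ is \emph{good of type $s$}. Adjacent good boxes have the same type, since their neighborhoods share at least $\ell^d$ cubes. A \emph{contour} is a connected component of the set of bad boxes. Its \emph{width} is its diameter plus one.

\begin{lemma}\label{lem:walls}
There is a partition $\cP=(\cA_0,\cA_1,\cW)$ of the boxes, determined by $n$ and with a translation-invariant law, that has the following properties.
\begin{enumerate}
\item $\cW$ is a union of contours. The sets $\cA_0$ and $\cA_1$ are not adjacent, and each box of $\cA_s$ adjacent to $\cW$ is good of type $s$.
\item $\prob[j\in\cA_s\text{ and $j$ is not good of type }s]\le C\gamma$.
\item $q_s:=\prob[j\in\cA_s]\ge1/4$ for $s=0,1$, and $\E|\cW|\ge1/2$.
\item $H(\cP)\le Cb\,\E|\cW|$.
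\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta_k$ be the probability that a given box lies in a contour of width at least $k$. Let $R$ be the least $k\in[1,L'/10]$ with $\eta_k\ge e^{-bk}$. If there is no such $k$, put $R=\lfloor L'/10\rfloor$. Call a contour \emph{small} if its width is less than $R$, and let $\cW$ be the union of the other contours.

\emph{Part 1.} A small contour $\Gamma$ lifts to $\Z^d$, so it has a hull. A box outside the hull and adjacent to it is adjacent to $\Gamma$, and is therefore good. By (L3), all these boxes have the same type, which we call the outer type of $\Gamma$. Any other contour either lies inside the hull, in which case it is small, or lies outside the hull and is not adjacent to it. It follows that the maximal hulls of small contours are adjacent neither to each other nor to $\cW$. Assign each maximal hull to the set $\cA_s$ given by its outer type. The remaining boxes outside $\cW$ are good, and we assign them according to their own type. This gives part 1.

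\emph{Part 2.} A box as in part 2 lies in the hull of a contour of some width $k<R$, and this contour passes within distance $k$ of it. The probability of this is at most $\sum_{k\ge1}(2k+1)^de^{-bk}\le C\gamma$.

\emph{Part 3.} Pick a uniformly random cube. By part 2, \eqref{eq:pbad} and \eqref{eq:pure}, with probability at least $1-C\theta^{1/(d-1)}$ there is an $s$ such that the cube has type $s$ and its box lies in $\cA_s$. A cube that has a type is not spoiled, and $\E y_v^2\le C$. By the Cauchy--Schwarz inequality, for small $\theta$,
\[
\E\,\Big|L^{-d}\sum_vy_v-1-(r-1)\frac{|\cA_1|}{L'^d}\Big|\le\frac{r-1}{50}.
\]
Also $L^{-d}\sum_vy_v\to(1+r)/2$ in mean. Thus $\E\big||\cA_1|/L'^d-\frac12\big|\le\frac1{40}$ for large $L'$, while $\E|\cW|/L'^d\le\frac1{100}$ by \eqref{eq:pbad}. Hence $q_0,q_1\ge1/4$. By Markov's inequality, $\cA_0$ and $\cA_1$ are both nonempty with probability at least $1/2$. In that case $\cW$ is nonempty by part 1.

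\emph{Part 4.} Part 3 gives $\eta_R\ge L'^{-d}/2$. So for large $L'$ we have $\eta_R\ge e^{-bR}$ in both cases of the definition of $R$. An event of probability $p$ has entropy at most $tp+e^{-t}$ for every $t\ge0$. Apply this with $t=2b|\Gamma|$ to the event that a given connected set $\Gamma$ is a component of $\cW$. Such a set has $|\Gamma|\ge R$, so (L1) gives
\[
H(\cW)\le2b\,\E|\cW|+L'^d\sum_{k\ge R}C^ke^{-2bk}\le2b\,\E|\cW|+L'^de^{-bR}\le(2b+1)\,\E|\cW| .
\]
The complement of $\cW$ has at most $3^d|\cW|+1$ components, and each lies in $\cA_0$ or in $\cA_1$. Since $\E|\cW|\ge1/2$, part 4 follows.
\end{proof}

We cut configurations along a shifted grid, so that the cuts avoid most defects. For $u\in\{0,\dots,\ell-1\}^d$, the \emph{shifted box} $j$ is $u+\ell(j+[0,1)^d)$. For a set $\mathcal S$ of box indices, let $\mathcal S(u)$ be the set of cubes in the corresponding shifted boxes. Put
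\[
t_v(n)=\int_vw_x(\trho)\,dx+\Err_v(n),\qquad
\Phi_{\mathcal S}(u)=\frac1NH\big(n_{\mathcal S(u)}\mid\cP\big)-\E\sum_{v\in\mathcal S(u)}t_v(n)
\]
for $\mathcal S\in\{\cA_0,\cA_1,\cW\}$. Let $\Phi_{\mathcal S}$ be the average of $\Phi_{\mathcal S}(u)$ over $u$. The next proposition says that neither phase contributes much more than its share of $F$.

\begin{proposition}\label{prop:unmix}
For $s=0,1$ we have $\Phi_{\cA_s}\le q_sF+C\gamma\ell^{d-1}\E|\cW|$.
\end{proposition}

\subsection{Proof of Theorems~\ref{thm:molecule} and~\ref{thm:convex} Assuming Proposition~\ref{prop:unmix}}

Since $\Cost(n)=\sum_vt_v(n)$, subadditivity of entropy in \eqref{eq:var} gives
\begin{equation}\label{eq:split}
F\le H(\cP)/N+\Phi_{\cA_0}+\Phi_{\cA_1}+\Phi_{\cW}.
\end{equation}
All boxes within distance $3$ of a costly box belong to its contour. Therefore $\cW$ contains at least $7^{-d}|\cW|$ costly boxes, and these lie inside $\cW(u)$ for every $u$. By \eqref{eq:code} and the lower bound on $\Err_v$,
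\[
\Phi_{\cW}\le\big(C\delta\ell^d-7^{-d}\theta\ell^{d-1}\big)\E|\cW|=\big(C\gamma-7^{-d}\theta\big)\ell^{d-1}\E|\cW| .
\]
Lemma~\ref{lem:walls} gives $H(\cP)/N\le C\gamma\,\E|\cW|$. Inserting these bounds and Proposition~\ref{prop:unmix} into \eqref{eq:split}, we obtain
\[
(1-q_0-q_1)F\le\big(C\gamma-7^{-d}\theta\big)\ell^{d-1}\E|\cW| .
\]
On the other hand, $1-q_0-q_1=\E|\cW|/L'^d$ and $F\ge-C\delta L^d$. So the left side is at least $-C\gamma\ell^{d-1}\E|\cW|$. As $\E|\cW|>0$, we conclude that $\theta\le C\gamma=C\theta^{d/(d-1)}$, which is false for small $\theta$. Hence $\mathsf p$ is not differentiable everywhere. The two particles of Proposition~\ref{prop:particles} give the two theorems. \hfill\qed

\subsection{Proof of Proposition~\ref{prop:unmix}}

Fix $s$, and write $\cA=\cA_s$ and $q=q_s$. The shift $u$ is fixed until Step 4.

\paragraph{Step 1: Overlaying Samples.} Let $(n^i,\cP^i)$, $i\ge1$, be independent copies of $(n,\cP)$. Let $I(j)$ be the least $i$ with $j\in\cA^i$. For a cube $v$ or a point $x$ in the shifted box $j$, write $I(v)=I(x)=I(j)$. Let $n^*$ agree with $n^{I(v)}$ on each cube $v$. This is the dead leaves construction of Matheron \cite{Mat68}.

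The set $\{j:I(j)\ge i\}$ is independent of the $i$-th sample, and contains each box with probability $(1-q)^{i-1}$. The samples remain independent given $\cP^*=(\cP^i)_{i\ge1}$. Apply Shearer's inequality to the $i$-th sample conditionally on $\cP^i$, and sum over $i$. Together with linearity of expectation, this gives
\begin{equation}\label{eq:shearer}
H(n^*\mid\cP^*)\ge\frac1qH\big(n_{\cA(u)}\mid\cP\big),\qquad
\E\sum_vt_v\big(n^{I(v)}\big)=\frac1q\,\E\sum_{v\in\cA(u)}t_v(n).
\end{equation}

A \emph{seam} is a pair of adjacent indices $j,j'$ with $I(j)\ne I(j')$. The probability that a given adjacent pair is a seam equals
\[
\frac{\prob[\text{exactly one of }j,j'\text{ is in }\cA]}{\prob[\text{at least one of }j,j'\text{ is in }\cA]}\le\frac{2\,\prob[j\in\cW]}q .
\]
So the number $\Sigma$ of seams satisfies $\E\Sigma\le C\,\E|\cW|$.

Call a seam \emph{regular} if $j$ is good of type $s$ in sample $I(j)$, and $j'$ is good of type $s$ in sample $I(j')$. Suppose that $I(j)<I(j')$. Then the first condition holds by part 1 of Lemma~\ref{lem:walls}. Given the values of $I(j)$ and $I(j')$, sample $I(j')$ is distributed as $n$ conditioned on $j'\in\cA$. So the second condition fails with probability at most $C\gamma$, by parts 2 and 3. The expected number of irregular seams is therefore at most $C\gamma\,\E|\cW|$.

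\paragraph{Step 2: Repairing the Seams.} First \emph{erase} each cube that is adjacent to a cube with a different value of $I$, by setting its counts to zero.

Next, consider a seam whose shifted boxes share a face. A \emph{patch} is a block of cubes that is bisected by this face, has thickness $2T$, and has all other sides equal to $T^2$. Its \emph{area} is $T^{2(d-1)}$. Place patches in a grid along the face, with gaps of $4$ cubes, and at distance at least $3T$ from the boundary of the face. Since $\ell$ is large, they cover all but a fraction $C/T$ of the face. Patches on the same or on different faces are neither overlapping nor adjacent.

A patch is \emph{clean} if, on its $1$-neighborhood, each of $\trho^{\,I(j)}$ and $\trho^{\,I(j')}$ is within $\Delta$-distance $1/T$ of a ground state of type $s$. In particular, no cube of that neighborhood is spoiled in either sample. We overwrite the counts in each clean patch as follows. If $s=0$, we use the rounding of the constant $1$. If $s=1$, let the two ground states be $\nu_*(x_1-\phi)$ and $\nu_*(x_1-\phi')$, with $\phi,\phi'\in[0,1]$. We use the rounding of
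\[
\nu_*\big(x_1-\phi(x)\big),
\]
where $\phi(x)$ is affine in the coordinate normal to the face, equals $\phi$ at the end of the patch in box $j$, and equals $\phi'$ at the other end.

Let $n'$ be the resulting count vector. Let $Q$ be the union of the clean patches, let $\cD_0$ be the set of erased cubes outside $Q$, and put $\cD=\cD_0\cup Q$.

\paragraph{Step 3: The Price of the Repair.} Proposition~\ref{prop:patch} applies to $n'$ with $V_i=\{v\notin\cD:I(v)=i\}$. We compare $w_x(\rho')$ with $w_x(\trho^{\,I(x)})$. On each cube that meets the window at $x$, the profile $\rho'$ either equals $\trho^{\,I(x)}$ or is bounded by $C$. Since $h\ge0$ and all trimmed masses are at most $M$,
\[
w_x(\rho')\le w_x\big(\trho^{\,I(x)}\big)+C\qquad\text{for every }x .
\]
The two excesses are equal if the window misses $\cD$. The windows that meet a given clean patch are of three kinds.
\begin{enumerate}
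\item Windows inside the patch. There $\rho'$ is uniformly within $C/T$ of a ground state, so $w_x(\rho')\le C/T^2$ by \eqref{eq:near}. Their centers have volume at most $2T$ times the area.
\item Windows that cross an end of the patch and no lateral side. There $\rho'$ is within $\Delta$-distance $C/T$ of a ground state, so $w_x(\rho')\le C/T$ by \eqref{eq:near}. Their centers have volume at most twice the area.
\item Windows that cross a lateral side. Their centers have volume at most $CT\cdot T^{2(d-2)}$, which is $C/T$ times the area.
\end{enumerate}
So each clean patch increases the total excess by at most $C\gamma$ times its area.

Every cube of $\partial V_i$ is adjacent to $\cD$, and every cube of $\partial^*V_i$ is adjacent to $\cD_0$. Also $\delta|Q|\le2\delta T\ell^{d-1}\Sigma\le2\gamma\ell^{d-1}\Sigma$. Write $y^*_v$ for the masses of $n^*$, and use $\Err_v(n^{I(v)})\ge\delta y^*_v-C\delta$ for $v\in\cD$. Proposition~\ref{prop:patch} now gives
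\begin{equation}\label{eq:price}
\Cost(n')+\sum_{v\in\cD}(\delta y_v^*+2\delta)\le\sum_vt_v\big(n^{I(v)}\big)+C|\cD_0|+C\gamma\ell^{d-1}\Sigma .
\end{equation}

To recover $n^*$ from $n'$ and $\cP^*$, it suffices to know which patches are clean and what the counts of $n^*$ on $\cD$ are. The patches are determined by $\cP^*$, and there are at most $|\cD|$ of them. By \eqref{eq:code}, since $N$ is large,
\[
H(n')\ge H(n^*\mid\cP^*)-H(n^*\mid n',\cP^*)\ge H(n^*\mid\cP^*)-N\,\E\sum_{v\in\cD}(\delta y^*_v+2\delta).
\]
Use $n'$ as a competitor in \eqref{eq:var}. With \eqref{eq:shearer} and \eqref{eq:price}, this yields
\begin{equation}\label{eq:compete}
F\ge\frac{\Phi_{\cA}(u)}q-C\,\E|\cD_0|-C\gamma\ell^{d-1}\E|\cW| .
\end{equation}

\paragraph{Step 4: Most Patches Are Clean.} It remains to show that the average of $\E|\cD_0|$ over $u$ is at most $C\gamma\ell^{d-1}\E|\cW|$. The seams and their regularity do not depend on $u$. An irregular seam contributes at most $C\ell^{d-1}$ cubes to $\cD_0$, which is acceptable by Step 1. Any seam erases at most $C\gamma\ell^{d-1}$ cubes outside its patches.

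Fix the samples and a regular seam with a common face. The patches and their $2$-neighborhoods lie in the unshifted boxes within distance $2$ of both $j$ and $j'$. In each of the two samples, these boxes carry total excess at most $C\theta\ell^{d-1}$. Let $\kappa=\kappa(T)$ be given by Lemma~\ref{lem:rigid} for the $1$-neighborhood of a patch and $\epsilon=1/T$. If a patch is not clean, then one of the following holds in one of the two samples.
\begin{enumerate}
\item Its $2$-neighborhood carries excess greater than $\kappa$. A given point is within distance $T+2$ of the face for at most a fraction $CT/\ell$ of the shifts. So the average number of such patches is at most $CT\theta\ell^{d-2}/\kappa$. Since $\ell$ is large, their average total area is at most $\gamma\ell^{d-1}$.
\item The trimmed profile on the patch is within $\Delta$-distance $1/T\le(r-1)/100$ of a ground state of type $1-s$. Then all cubes of the patch have type $1-s$. A given cube touches the face for at most a fraction $2/\ell$ of the shifts. By \eqref{eq:pure}, the average total area of such patches is at most $C\gamma\ell^{d-1}$.
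\end{enumerate}
A patch that is not clean contributes twice its area to $|\cD_0|$. This proves the required bound. Averaging \eqref{eq:compete} over $u$ completes the proof. \hfill\qed

\section{The Soft Repulsion}

\begin{proof}[Proof of Theorem~\ref{thm:soft}]
The kernel $K$ of Section~\ref{sec:kernel} has the stated properties. Corollary~\ref{cor:global} and Section~\ref{sec:main} use the form of the interaction only through Proposition~\ref{prop:patch}. So it suffices to prove that proposition for $\varphi=K/N$.

Let $\mathcal H$ be the total pair energy, and put $\Theta(n)=-\log\E_{\pi_n}e^{-\mathcal H}$. Let $X$ have density $e^{\Theta(n)-\mathcal H}$ with respect to $\pi_n$. Modify $D(S\mid U)$ by adding $1/N$ times the expected energy of the pairs that lie in $S\cup U$ but not in $U$. Then $D$ is still nonnegative and increasing in $U$, it obeys the chain rule, and $\Theta(n)/N=\sum_vD(v\mid{<}v)$.

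Suppose that no cube of $v^+$ is overfull. For all positions of the particles in their cells, the pairs that lie in $\{v\}\cup U$ but not in $U$ have energy within $C(\sigma N+1)$ of $N\En_\rho(v\mid U)$. In particular, the conditional density of $X_v$ given all other particles is at most $e^{C(\sigma N+1)}$. This gives part 2 of Lemma~\ref{lem:entropy}. Filling the cubes of $Q$ with independent uniform points gives \eqref{eq:trial}. The rest of the proof of Proposition~\ref{prop:patch} is unchanged.
\end{proof}

\section{Discussion}

We have shown that exclusion alone can make the density of a one-species continuum gas jump. Our particles were designed for the proof, and three limitations remain. First, the molecule of Theorem~\ref{thm:molecule} is disconnected, has a very large number of atoms, and does not rotate. Hard spheres are not covered. Second, the convex particle of Theorem~\ref{thm:convex} needs compact extra directions. Is there a convex example in Euclidean space? Unrolling the torus does not immediately give one, because our isoperimetric gain $\theta^{1/(d-1)}$ deteriorates as the number of unbounded directions grows. Third, we prove a jump of the density but make no claim about long-range order of the layers. It would be interesting to show that the dense phase breaks translation invariance when $d\ge3$.

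\appendix

\section{Omitted Proofs from Section~\ref{sec:construction}}\label{app:omitted}

Let $\mathcal O=\{(\lambda,\beta_1,\beta_2):\lambda>10^4,\ 0<\beta_1,\beta_2<1\}$. For parameters in $\mathcal O$ we have $\Psi(\nu)\ge\int h(\nu)+\frac\lambda2(\hat\nu_0-1)^2-2\hat\nu_0^2$. So a sequence on which $\Psi$ is bounded above has bounded entropy, and hence has a subsequence that converges weakly in $L^1$. Along it the Fourier coefficients converge, and $\int h(\nu)$ is lower semicontinuous.

\subsection*{Proof of Proposition~\ref{prop:kernel}}

Let $\mathcal C$ be the set of parameters for which $\Psi\ge0$. It is closed and convex, since $\Psi(\nu)$ is affine in the parameters. Put $\mu(\nu)^2=|\hat\nu_1|^2+|\hat\nu_2|^2$.

\paragraph{A boundary point with a nonconstant zero.} We have $h(\nu)\ge\nu g-e^g+1$ for every $g$. Taking $g=2t\,\mathrm{Re}\sum_{j=1,2}\hat\nu_je^{2\pi ijx_1}$ gives
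\begin{equation}\label{eq:legendre}
\int h(\nu)\ge(2t-t^2)\mu^2-Ct^3\mu^3\qquad\text{whenever }0\le t\mu\le1 .
\end{equation}
Suppose that $\Psi(\nu)<0$. Then $\hat\nu_0\le2$, so $\mu^2\le8$. By \eqref{eq:legendre} with $t=1$, we also have $\mu\ge(1-\max_j\beta_j)/C$. By \eqref{eq:legendre} with a small constant $t$, we have $\int h(\nu)\ge\mu^2/C$, which is impossible if both $\beta_j$ are small. So $\mathcal C$ has interior points in $\mathcal O$.

On the other hand, $\nu=1+2t(\cos2\pi x_1+\cos4\pi x_1)$ has $\mu^2=2t^2$ and $\int h(\nu)=2t^2-t^3+O(t^4)$. So the points of $\mathcal O$ with both $\beta_j$ close to $1$ are not in $\mathcal C$. Hence $\partial\mathcal C$ meets $\mathcal O$. The points with a unique supporting hyperplane are dense in the boundary of a convex set with nonempty interior. We fix such a point in $\mathcal O$.

Approach this point from outside $\mathcal C$, choose for each parameter a function with $\Psi<0$, and pass to a weak limit. The limit has $\mu>0$ and $\Psi\le0$, so it is a nonconstant zero of $\Psi$. The only zero with $\mu=0$ is the constant $1$.

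\paragraph{All nonconstant zeros have the same mean and amplitudes.} Let $\nu$ be a nonconstant zero. The affine function that sends the parameters to $\Psi(\nu)$ defines a supporting hyperplane of $\mathcal C$. By uniqueness, the vector
\[
\Big(\int h(\nu),\ (\hat\nu_0-1)^2,\ |\hat\nu_1|^2,\ |\hat\nu_2|^2\Big)
\]
is independent of $\nu$ up to a positive factor. The equations $\Psi(\nu)=0$ and $\frac d{dt}\Psi(t\nu)|_{t=1}=0$ together give $\int h(\nu)=(1+\lambda)(\hat\nu_0-1)$. Thus $\hat\nu_0>1$, and the ratio of the first two entries determines $\hat\nu_0$. Consequently $r=\hat\nu_0$, $m_1=|\hat\nu_1|$ and $m_2=|\hat\nu_2|$ are independent of $\nu$.

\paragraph{They are translates of each other.} For angles $\vartheta=(\vartheta_1,\vartheta_2)$, put $g_\vartheta=2\sum_j\beta_jm_j\cos(2\pi jx_1-\vartheta_j)$. Completing the squares shows that every $\nu'$ with mean $r$ satisfies
\[
0\le\Psi(\nu')\le\int h(\nu')-\int\nu'g_\vartheta+\frac\lambda2(r-1)^2+\sum_j\beta_jm_j^2 .
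\]
The right side vanishes when $\nu'=\nu$ and $\vartheta_j=-\arg\hat\nu_j$, so this pair minimizes it. By the variational principle, $\nu=re^{g_\vartheta}/\int e^{g_\vartheta}$, and $\vartheta$ maximizes $\int e^{g_\vartheta}$. Expanding the exponential gives $\int e^{g_\vartheta}=\sum_{k\ge0}c_k\cos k(2\vartheta_1-\vartheta_2)$, where all $c_k\ge0$, and $c_1>0$ if $m_1m_2>0$. In that case $\vartheta_2=2\vartheta_1$ modulo $2\pi$. If one amplitude vanishes, its angle is irrelevant and we may impose the same relation. So $\nu$ is a translate of $\nu_*=re^{g_0}/\int e^{g_0}$. All translates are zeros, since $\Psi$ is translation invariant. \hfill\qed

\subsection*{Proof of Lemma~\ref{lem:rigid}}

First suppose that $\Psi(\nu_k)\to0$. A subsequence converges weakly to a ground state $\nu$. The Fourier terms of $\Psi$ converge, so $\int h(\nu_k)\to\int h(\nu)$. Since $\log\nu$ is bounded,
\[
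\int\nu\,h(\nu_k/\nu)=\int h(\nu_k)-\int h(\nu)-\int(\nu_k-\nu)\log\nu\longrightarrow0 .
\]
Hence $\nu_k\to\nu$ in measure, and Scheff\'e's lemma gives $\Delta(\nu_k,\nu)\to0$.

If the lemma fails, there are profiles $\rho_k$ that stay at $\Delta_S$-distance more than $\epsilon$ from every ground state, and whose total excess near $S$ tends to $0$. Along a subsequence, $w_x(\rho_k)\to0$ for almost every $x$ in the $1$-neighborhood of $S$. Choose finitely many such $x$ whose open windows cover $S$ and have a connected union. Along a further subsequence, $\rho_k$ converges in $\Delta$ to a ground state on each of these windows. Ground states are real-analytic, so two of them that agree on an open set are equal. Therefore $\rho_k$ converges on $S$ to a single ground state, which is a contradiction. \hfill\qed

\end{document}
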